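\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ha}{\mathcal H^{d-1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The minimal switching action]{Sharp interface limit of the minimal switching action for the stochastic Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

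\begin{abstract}
We consider the large deviation cost for the stochastic Allen--Cahn equation to switch between its two stable states in a given time. Kohn, Otto, Reznikoff and Vanden-Eijnden raised the problem of finding the sharp interface limit of this cost, and the answer was known in one space dimension. We prove that the limit exists in every dimension and is given by an explicit variational problem for smooth evolutions of hypersurfaces. We first show that optimal paths are monotone in time and move at least as fast as their curvature. We then use this structure to approximate their sharp interface limits by smooth evolutions without increasing the cost.
\end{abstract}

\maketitle

\section{Introduction}

The Allen--Cahn equation
\begin{equation}\label{eq:ac}
\partial_tu=\Delta u-\eps^{-2}W'(u)
\end{equation}
describes the relaxation of a non-conserved order parameter towards the minima $\pm1$ of a double-well potential $W$. It is a gradient flow of
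\[
E_\eps(u)=\int\frac\eps2|\nabla u|^2+\frac1\eps W(u)\,dx .
\]
As $\eps\to0$, this energy converges to $c_0=\int_{-1}^1\sqrt{2W}$ times the area of the phase boundary \cite{MM}, and \eqref{eq:ac} converges to mean curvature flow \cite{Chen,ESS,Ilm}.

Small noise adds rare events to this picture. For fixed $\eps$ they are described by large deviation principles; see \cite{FJ,HW} for additive noise and Heida and R\"oger \cite{HR} for a stochastic flux term. For additive noise the rate function is the action
\begin{equation}\label{eq:action}
\cS_\eps(u)=\frac\eps4\int_0^T\!\!\int\big(\partial_tu-\Delta u+\eps^{-2}W'(u)\big)^2\,dx\,dt .
\end{equation}
The basic rare event is a switch from $-1$ to $+1$ in time $T$. Its cost is
\begin{equation}\label{eq:min}
\A_\eps(T)=\inf\{\cS_\eps(u):\ u(\cdot,0)=-1,\ u(\cdot,T)=1\}.
\end{equation}

Following the computations in \cite{ERV}, Kohn, Otto, Reznikoff and Vanden-Eijnden \cite{KORV} studied \eqref{eq:min} as $\eps\to0$. They proposed that it is governed by the reduced action
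\begin{equation}\label{eq:korv}
\frac{c_0}4\int_0^T\!\!\int_{\Sigma_t}(v+\kappa)^2\,d\Ha\,dt+(\text{energy of nucleated interfaces}),
\end{equation}
where $v$ and $\kappa$ are the normal velocity and the mean curvature of the interface $\Sigma_t$. They proved upper and lower bounds that agree in their scaling. In one space dimension the problem was solved in \cite{KRT}, see also \cite{WT}. In dimensions two and three, Mugnai and R\"oger \cite{MR} used \cite{RS} to bound $\liminf\cS_\eps$ from below by a version of \eqref{eq:korv} for evolving varifolds. That functional was studied further in \cite{MaR}, and Bertini, Butt\`a and Pisante \cite{BBP} proved a corresponding large deviation upper bound. Recovery sequences, however, are known only for regular evolutions. As pointed out in \cite{BBP}, a density theorem connecting the two classes is missing. In particular, these results leave open whether $\A_\eps(T)$ converges when $d\ge2$.

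Here we close this gap for the switching problem in all dimensions. The starting point is that minimizers of \eqref{eq:min} satisfy
\[
\partial_tu\ge|\Delta u-\eps^{-2}W'(u)| .
\]
Their limit is therefore described by an arrival time $\tau\in BV$, and its time reversal is a subsolution of mean curvature flow. The limit may still contain invisible multiple interfaces, and we have no regularity theory for it. The main part of the paper is a density theorem for such limits. We regularize $\tau$ by an inf-convolution, whose effect on the cost is controlled by the subsolution property. This fails near points where the new phase nucleates. We show that those points can be covered by convex sets whose total perimeter is paid for, with the sharp constant, by the singular part of the action.

Section~\ref{s:main} states the results. Section~\ref{s:prel} contains the estimates for $\eps>0$, and Section~\ref{s:up} the upper bound. In Section~\ref{s:lim} we study the limit of minimizers, in Section~\ref{s:nuc} we cover the nucleation set, and in Section~\ref{s:dens} we prove the density theorem and the main results.

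\section{Notation and main results}\label{s:main}

Let $d\ge2$, $\T=\R^d/\mathbb Z^d$, $T>0$ and $W(u)=\frac12(1-u^2)^2$, so that $c_0=\frac43$. Sets and functions on $\T$ are identified with their periodic lifts. We write $|F|$ for volume, $P(F)$ for perimeter, and
\[
e=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\quad
\xi=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps,\quad
w=\Delta u-\frac{W'(u)}{\eps^2},\quad
G(u)=\int_{-1}^u\!\sqrt{2W}.
\]
We write $e(u)$, $w(u)$ when the function has to be specified, and call $\partial_tu-w$ the \emph{forcing} of $u$. The action is defined on $\mathcal X=H^1(0,T;L^2)\cap L^2(0,T;H^2)\cap L^6(\T\times(0,T))$ and is $+\infty$ elsewhere.

\subsection{The limit problem}
A smooth Morse function $\tau:\T\to(0,T)$ describes an evolution $\{\tau\le t\}$ from $\emptyset$ to $\T$. Its normal, velocity and mean curvature are
\[
\nu=\nabla\tau/|\nabla\tau|,\qquad v=1/|\nabla\tau|,\qquad\kappa=\dv\nu .
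\]
Both $v$ and $\kappa$ are integrable, and $\int_\T\kappa=0$. By the coarea formula the first term of \eqref{eq:korv} charges $c_0(v+\kappa)^2/4v$ per unit of swept volume. We use the monotone envelope of this expression. For $v\ge0$ let
\[
\ell(v,\kappa)=\inf_{v'>v}\frac{(v'+\kappa)^2}{4v'}=
\begin{cases}0&\kappa\le-v,\\ (v+\kappa)^2/4v&|\kappa|<v,\\ \kappa&\kappa\ge v,\end{cases}
\qquad L(v,\kappa)=v\,\ell(v,\kappa).
\]
The function $\ell$ is Lipschitz, one-homogeneous and nondecreasing in both variables. For $v>0$ it equals $(v+\kappa)^2/4v$ if and only if $|\kappa|\le v$. Moreover
\begin{equation}\label{eq:ell}
\ell(v,\kappa)\le\kappa_++v/4,\qquad\ell(v,\kappa)\le v\ \text{ if }\kappa\le v .
\end{equation}
We define
\[
\cS(\tau)=c_0\int_\T\ell(v,\kappa)\,dx,\qquad
\A(T)=\inf\{\cS(\tau):\ \tau:\T\to(0,T)\text{ is a Morse function}\}.
\]
From $\int\kappa=0$ and $\ell-\kappa/2=\inf_{v'>v}\frac14(v'+\kappa^2/v')$ we get $\cS(\tau/s)\le s\cS(\tau)$ for $s\ge1$. Hence
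\begin{equation}\label{eq:scale}
\A(T)\le s\,\A(sT)\qquad(s\ge1).
\end{equation}

\subsection{Convergence of the minimal action}

\begin{thm}\label{thm:main}
For every $d\ge2$ and $T>0$,
\[
\lim_{\eps\to0}\A_\eps(T)=\A(T).
\]
\end{thm}

The next theorem shows that the envelope is inactive on optimal paths, so that their cost has exactly the form \eqref{eq:korv}.

\begin{thm}\label{thm:paths}
Minimizers $u_\eps$ of \eqref{eq:min} exist and are nondecreasing in time. Every sequence $\eps\to0$ has a subsequence along which $u_\eps\to\operatorname{sign}(t-\tau(x))$ in $L^1$, where $\tau\in BV(\T)$ has approximate gradient $\nabla\tau\ne0$ almost everywhere. With $v=1/|\nabla\tau|$ we have $|\kappa|\le v$ almost everywhere and
\[
\A(T)=\frac{c_0}4\int_0^T\!\!\int_{\Sigma_t}(v+\kappa)^2\,d\Ha\,dt+\cN .
\]
Here $\Sigma_t$ is the moving part of the phase boundary, $\kappa$ is its weak mean curvature, and the nucleation cost $\cN$ is the singular part of the production of interfacial energy. These objects are defined in Section~\ref{s:lim}.
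\end{thm}

\subsection{The probability of switching}
For $d=2,3$ let $u^{\eps,\sigma}$ be the renormalized solution of $\partial_tu=w(u)+\sqrt{2\sigma/\eps}\,\dot B$ with $u(\cdot,0)=-1$, where $\dot B$ is space-time white noise. By \cite{HW} it satisfies, as $\sigma\to0$, a large deviation principle with rate function $\cS_\eps$ in $C([0,T];Y)$, for a H\"older space $Y$ of negative order.

\begin{cor}\label{cor}
With either $\liminf$ or $\limsup$ as the innermost limit,
\[
\lim_{\eps\to0}\,\lim_{\gamma\to0}\,\lim_{\sigma\to0}\ \sigma\log\mathbb P\big(\|u^{\eps,\sigma}(T)-1\|_Y<\gamma\big)=-\A(T).
\]
\end{cor}

\begin{rem}
We do not identify the $\Gamma$-limit of $\cS_\eps$ at arbitrary paths. We also do not claim that $\A(T)$ is unchanged if $\ell$ is replaced by $(v+\kappa)^2/4v$ in the infimum over \emph{smooth} functions. The envelope lets a smooth competitor wait at no cost, and Lemma~\ref{lem:obst} shows that this gives no advantage for $\eps>0$.
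\end{rem}

\section{Preliminaries}\label{s:prel}

\subsection{Monotonicity of minimizers}
Initial data in $H^1\cap L^4$ and a forcing in $L^2$ determine a unique $u\in\mathcal X$, which depends monotonically on both. On $\mathcal X$ we have $\frac d{dt}E_\eps(u)=-\eps\int w\,\partial_tu$. The \emph{reversed path} $\hat u(x,t)=-u(x,T-t)$ has forcing $(\partial_tu+w)(x,T-t)$. Therefore
\begin{equation}\label{eq:rev}
\cS_\eps(\hat u)=\cS_\eps(u)-E_\eps(u(T))+E_\eps(u(0)),
\end{equation}
and if $u(0)=-1$, then
\begin{equation}\label{eq:apriori}
\sup_tE_\eps(u(t))+\eps\iint(\partial_tu)^2+w^2\le5\,\cS_\eps(u).
\end{equation}
For fixed $\eps$ this bounds $u$ in $\mathcal X$, so the direct method applies.

\begin{lem}\label{lem:mono}
The infimum \eqref{eq:min} is attained. Every minimizer satisfies $\partial_tu\ge|w|$ and, for $t\le T-\eps^2$,
\begin{equation}\label{eq:grad}
|u|\le1,\qquad\eps|\nabla u|+\eps^{3/2}[\nabla u(\cdot,t)]_{C^{1/2}}\le C(d).
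\end{equation}
\end{lem}

\begin{proof}
Let $u$ minimize $\cS_\eps$ under the weaker constraints $u(0)=-1$, $u(T)\ge1$. The reversed path starts below $-1$ and ends at $1$. The path with the same forcing that starts at $-1$ is thus admissible, and \eqref{eq:rev} gives $E_\eps(u(T))=0$. So $u(T)=1$, and this problem has the same minimizers as \eqref{eq:min}. Replacing the forcing $f$ of $u$ by $f_+$ preserves the weaker constraints, hence $f\ge0$. The same applies to the minimizer $\hat u$. This proves $\partial_tu\ge|w|$ and thus $|u|\le1$.

The Euler--Lagrange equation is $\partial_tf+\Delta f=\eps^{-2}W''(u)f$, so $u$ and $f$ are smooth for $0<t<T$. Let $p_s$ be the heat kernel. Since $W''\ge-2$, for $\eps^2/2\le s<\eps^2$ and $t\le T-\eps^2$ we have
\[
f(t)\le e^2p_s*f(t+s)\le Cp_{\eps^2}*f(t+s).
\]
We average in $s$ and use $\int_0^Tf\,dt\le2\int_0^T\partial_tu\,dt=4$. This gives $f(t)\le C\eps^{-2}$. Thus $|\partial_tu-\Delta u|\le C\eps^{-2}$, and \eqref{eq:grad} follows from parabolic regularity.
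\end{proof}

We extend minimizers by $-1$ to negative times. By Lemma~\ref{lem:mono}, $s\mapsto u(\cdot,t-s)$ is a subsolution of \eqref{eq:ac}.

\subsection{Clearing out}
The next lemma combines Ilmanen's monotonicity formula \cite{Ilm} with a gradient bound in the spirit of Soner \cite{Son}.

\begin{lem}\label{lem:clear}
There are $R\ge2$ and $\eta>0$, depending only on $d$, with the following property. If $u$ is a minimizer, $t<T$, $Rr\le\frac14$, $\eps\le\eta r$ and
\[
\int_{B_{Rr}(y)}(re+1+u)(x,t)\,dx\le\eta r^d,
\]
then $u(y,t-r^2)<-\frac12$.
\end{lem}

\begin{proof}
Rescale to $r=1$ and set $\zeta=\exp(-\dist(\cdot,y))$. Let $U$ solve \eqref{eq:ac} on the rescaled torus with initial value $\max(u(\cdot,t),\chi)$. Here $\chi=-1$ in $B_{R-\eps}(y)$, $\chi=1$ outside $B_R(y)$, and $\chi$ is radially linear in between. Then $u(\cdot,t-1)\le U(\cdot,1)$, and
\[
m:=\int\zeta\,(e(U)+1+U)(x,0)\,dx\le\eta+CR^{d-1}\exp(-R)
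\]
is as small as we wish. We first show that
\begin{equation}\label{eq:xi}
\xi(U(\cdot,s))\le C\eps/s .
\end{equation}
By scaling it suffices to prove this for $\eps=1$. For $s>0$ write $U=\tanh z$, $p=|\nabla z|^2$, $h=1+\log\cosh z$ and $\mathcal D=\partial_s-\Delta+4U\nabla z\cdot\nabla$. From $\partial_sz=\Delta z-2U(p-1)$ we get
\[
\mathcal Dp\le-4(1-U^2)p(p-1),\qquad\mathcal Dh=2U^2(p+1)-(1-U^2)p .
\]
Let $s_0>0$ and $\gamma=1/(2(s-s_0))$. At a point where $p=1+\gamma h$ we have $\mathcal D(1+\gamma h-p)\ge-2\gamma^2h+2\gamma p>0$. The maximum principle gives $p\le1+\gamma h$. Letting $s_0\to0$ proves \eqref{eq:xi}, because $\xi=\frac12(1-U^2)^2(p-1)$.

For $x_0\in B_1(y)$ put $s_1=1+\eps^2$ and $I(s)=\sqrt{s_1-s}\,\big(p_{s_1-s}*e(U(s))\big)(x_0)$. The monotonicity formula \cite{Ilm} states that
\[
I'(s)\le\tfrac12(s_1-s)^{-1/2}\big(p_{s_1-s}*\xi(U(s))\big)(x_0).
\]
Using $\xi\le e$ for $s\le\frac12$ and \eqref{eq:xi} afterwards, we get $I(1)\le C(m+\eps)$. By \eqref{eq:xi} also $\eps|\nabla U(\cdot,1)|\le C$, so $U(x_0,1)=-\frac12$ would imply $I(1)\ge c$. Hence $U(\cdot,1)\ne-\frac12$ in $B_1(y)$.

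Finally, $\frac d{ds}\int\zeta e\le\int\zeta e-\frac\eps2\int\zeta(\partial_sU)^2$ yields $\int_0^1\!\int\zeta|\partial_sG(U)|\le Cm$. Therefore $\int_{B_1(y)}G(U(\cdot,1))\le Cm$, and $U(\cdot,1)<-\frac12$ in $B_1(y)$.
\end{proof}

\subsection{Estimates at a fixed time}
The arguments in the next lemma follow \cite{HT}.

\begin{lem}\label{lem:disc}
Let $u\in H^2_{\rm loc}(O)$ satisfy \eqref{eq:grad} in an open set $O$. Let $\zeta\in C^1_c(O;[0,1])$ and $0<\eta\le\frac12$. For small $\eps$ and with $C=C(d,\zeta,\eta)$,
\begin{align}
\int_{\{|u|\ge1-\eta\}}\zeta e&\le4\eta\int_{\{|u|<1-\eta\}}\zeta e+C\eps\int_O(e+|w|),\label{eq:well}\\
\int\zeta\xi_+&\le5\eta\int\zeta e+C\eps\int_O(e+|w|).\label{eq:disc}
\end{align}
\end{lem}

\begin{proof}
Let $b$ be the continuous odd function with $b(u)=u-1$ on $[1-\eta,1]$ that is linear on $[\eta-1,1-\eta]$. Then $|b|\le\sqrt{2W}$, $b'\ge-2\eta$ and $bW'\ge0$. For $|u|>1-\eta$ we have $b'=1$ and $bW'\ge W$. Multiplying the definition of $w$ by $\eps\zeta b(u)$ and integrating by parts gives \eqref{eq:well}.

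Bounded entire solutions of $\Delta u=W'(u)$ satisfy $\frac12|\nabla u|^2\le W(u)$ \cite{Mod}. By \eqref{eq:grad} and compactness there are $R,c>0$ such that $\eps\xi(x)\le\eta^3/2$ whenever $\eps^{2-d}\int_{B_{R\eps}(x)}|w|\le c$. At such points $\xi\le\eta e$ if $|u|<1-\eta$. The remaining points of $\operatorname{spt}\zeta$ have measure at most $C\eps^2\int_O|w|$, and $\xi\le C/\eps$ there. With \eqref{eq:well} this gives \eqref{eq:disc}.
\end{proof}

The stress tensor $M_\eps=eI-\eps\nabla u\otimes\nabla u$ satisfies $\dv M_\eps=-\eps w\nabla u$. Consider a sequence satisfying \eqref{eq:grad}, with $w$ bounded in $L^1$, such that $e\to\mu$ and $M_\eps\to M$ as measures. Then \eqref{eq:disc} gives
\begin{equation}\label{eq:M}
0\le M\le\mu I,\qquad\tr M\ge(d-1)\mu .
\end{equation}

\begin{lem}\label{lem:double}
Let $\eps_j\to0$ and let $u_j$ satisfy \eqref{eq:grad} in $O$. Assume that $\int_O(1+u_j+|w_j|)\to0$ and $e_j\to\mu$ as Radon measures. Let $N\subset O$ be compact with $\liminf_{r\to0}r^{1-d}\mu(B_r(y))\ge c>0$ for all $y\in N$. Then $N$ is rectifiable and $2c_0\Ha(N)\le\mu(O)$.
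\end{lem}

\begin{proof}
A limit $M$ of the stress tensors satisfies \eqref{eq:M} and $\dv M=0$. Testing with radial fields shows that $r^{1-d}\mu(B_r(y))$ is nondecreasing. So the $(d-1)$-density $\Theta$ of $\mu$ exists, and it is finite and bounded away from zero on $N$. By Preiss' theorem \cite{Pre}, a measure whose density exists and is positive and finite almost everywhere is rectifiable. Hence $N$ is rectifiable and $\mu=\Theta\Ha$ on $N$. It remains to show $\Theta\ge2c_0$ at points where $\mu$ has a tangent plane.

After a blow-up and a diagonal argument we may assume that the hypotheses hold locally in $\R^d$ with $\mu=\Theta\Ha|_{\{x_d=0\}}$. Write $x=(x',x_d)$. Testing $\dv M=0$ with $x_d\zeta(x)e_d$ gives $M_{dd}=0$. By \eqref{eq:M} and \eqref{eq:disc} it follows that $\eps_j|\nabla'u_j|^2+|\xi_j|\to0$ in $L^1_{\rm loc}$.

Let $F_j(x')=\int\zeta(x_d)e_j\,dx_d$, with a cut-off $\zeta$ equal to $1$ near $0$. The formula for $\dv M_\eps$ gives $\nabla'F_j=\dv'A_j+b_j$ with $A_j,b_j\to0$ in $L^1_{\rm loc}$. Allard's strong constancy lemma \cite{All} states that a locally $L^1$-bounded sequence of nonnegative functions with this property is precompact in $L^1_{\rm loc}$. Thus $F_j\to\Theta$ in $L^1_{\rm loc}$. By \eqref{eq:well}, for a small fixed $\eta$ we can therefore choose segments $\{x_j'\}\times(-1,1)$ on which
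\[
\int e_j\to\Theta,\qquad\int_{\{|u_j|\ge1-\eta\}}e_j\le\frac\Theta2,\qquad
\int\big(1+u_j+|\xi_j|+\eps_j|\nabla'u_j|^2\big)+\int_{\{|x_d|>1/2\}}e_j\to0 .
\]
On such a segment $u_j>\eta-1$ at some point with $|x_d|\le\frac12$, and $u_j\to-1$ at points on both sides of it. Between these points $u_j$ has an interior maximum $m_j>\eta-1$. If $m_j$ stayed away from $1$, then \eqref{eq:grad} would give $-\xi_j+\frac{\eps_j}2|\nabla'u_j|^2\ge c/\eps_j$ on an interval of length $c\eps_j$, which is excluded. So $m_j\to1$, and $\Theta\ge\liminf\int|\partial_dG(u_j)|\,dx_d\ge2c_0$.
\end{proof}

\section{The upper bound}\label{s:up}

\begin{lem}\label{lem:obst}
Let $\phi$ be smooth with $\phi(0)=-1$, $\phi(T)=1$ and $\partial_t\phi\ge0$. Then
\[
\A_\eps(T)\le\eps\iint L(\partial_t\phi,-w(\phi))\,dx\,dt .
\]
\end{lem}

\begin{proof}
The obstacle problem $\min\{u-\phi,\partial_tu-w(u)\}=0$, $u(0)=-1$, has a solution in $W^{2,1}_p$ for all $p<\infty$, provided that the obstacle lies in these spaces \cite{Fri}. By the maximum principle $\phi\le u\le1$, so $u(T)=1$. Put $f=\partial_tu-w(u)$ and $\tilde f=\partial_tu+w(u)$. By \eqref{eq:rev}, $\iint f^2=\iint\tilde f^2$.

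Now solve the same problem with the obstacle $\hat u$. The solution again connects $-1$ to $1$. Its forcing is nonnegative, vanishes off the contact set, and agrees with that of $\hat u$ almost everywhere on it. Hence
\[
\A_\eps(T)\le\frac\eps4\iint\tilde f_+^2=\frac\eps4\iint\big(f^2-\tilde f_-^2\big).
\]
The last integrand is nonpositive on $\{u>\phi\}$. Almost everywhere on $\{u=\phi\}$ we have $f=a+b\ge0$ and $\tilde f=a-b$, with $a=\partial_t\phi$ and $b=-w(\phi)$. There $f^2-\tilde f_-^2=4L(a,b)$.
\end{proof}

\begin{prop}\label{prop:up}
$\limsup_{\eps\to0}\A_\eps(T)\le\A(T)$.
\end{prop}

\begin{proof}
Let $\tau:\T\to(0,T)$ be a Morse function and $r=\eps^{2/3}$. Choose a smooth function $a$ with $a=v$ on $\{|\nabla\tau|\ge r\}$, with $a$ comparable to $1/r$ elsewhere, and with $|D^ka|\le C_ka^{k+1}$. Set
\[
b=\tfrac12a^2\nabla a\cdot\nabla\tau,\qquad s=t-\tau(x),\qquad z=as+bs^2 .
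\]
Then $|D^kb|\le C_ka^{k+3}$. In the region $a|s|\le\eps^{5/6}$ we have $a^2|s|\le C\eps^{1/6}$. Hence $z$ is comparable to $as$ there, and $0<\partial_tz\le Ca$, $|\nabla z|\le C$, $|\Delta z|\le Ca$. Where in addition $|\nabla\tau|>r$, the choice of $b$ gives
\[
\partial_tz=v+O(a^2|z|),\qquad|\nabla z|^2=1+O(a^2z^2),\qquad\Delta z=-\kappa+O(a^2|z|).
\]
Let $q$ be smooth and nondecreasing, with $q(y)=\pm1$ for $\pm y\ge|\log\eps|+1$ and $\|q-\tanh\|_{C^2}\le C\eps^2$. Put $\phi=q(z/\eps)$ if $a|s|\le\eps^{5/6}$, and $\phi=\operatorname{sign}s$ otherwise. For small $\eps$, Lemma~\ref{lem:obst} applies and gives
\[
\A_\eps(T)\le\int_\T\int_0^T\ell\big(\eps\partial_t\phi,-\eps w(\phi)\big)\,\partial_t\phi\,dt\,dx .
\]
The set $\{|\nabla\tau|\le r\}$ contributes $O(r^d/\eps)=o(1)$. Outside it,
\[
\eps\partial_t\phi=vq'(z/\eps)+O(\eps v^2),\qquad-\eps w(\phi)=\kappa q'(z/\eps)+O(\eps v^2).
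\]
There the inner integral equals $\ell(v,\kappa)\int_\R q'^2+O(\eps^{1/3}v)$. Since $\int q'^2\to c_0$ and $v\in L^1$, we obtain $\limsup\A_\eps(T)\le\cS(\tau)$.
\end{proof}

\section{The sharp interface limit of minimizers}\label{s:lim}

From now on $u_\eps$ are minimizers along a sequence $\eps\to0$ for which $\A_\eps(T)$ converges to some $\A_*\le\A(T)$. Constants may depend on $d$ and $T$.

\subsection{Compactness}
We proceed as in \cite{KRT,MR}. Set
\[
J_\eps=-\eps\partial_tu\nabla u,\quad H_\eps=\eps w\nabla u,\quad\Pi_\eps=-\eps w\,\partial_tu,\quad
\omega_\eps=\eps(\partial_tu)^2,\quad\alpha_\eps=\tfrac\eps4(\partial_tu-w)^2 .
\]
By \eqref{eq:apriori}, along a subsequence these quantities and $e$, $M_\eps$ converge to measures $J,H,\Pi,\omega,\alpha$ and $\mu=\mu_t\,dt$, $M=M_t\,dt$ on $\T\times[0,T]$. They satisfy
\begin{equation}\label{eq:balance}
\partial_t\mu+\dv J=\Pi\le\alpha,\qquad\dv M=-H .
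\end{equation}
Since $\iint|w|\le\iint\partial_tu_\eps=2$, also \eqref{eq:M} holds. Let $\beta$ be the spatial marginal of $\Pi_+$. We define $\cN$ as the mass of the part of $\beta$ that is singular with respect to Lebesgue measure.

The functions $G(u_\eps)$ are bounded in $BV$ and monotone in $t$. We may thus assume that $u_\eps\to\operatorname{sign}(t-\tau_*(x))$ in $L^1$ for some $\tau_*\in BV(\T;[0,T])$. Let $E_t=\{\tau_*\le t\}$, and let $\lambda$ be the image of Lebesgue measure under $x\mapsto(x,\tau_*(x))$. Then $\partial_tu_\eps\to2\lambda$ and $\partial_tG(u_\eps)\to c_0\lambda$. Lemma~\ref{lem:mono} gives $|J|+|H|\le C\lambda$, since times $t>T-\eps^2$ contribute $O(\eps)$ by \eqref{eq:apriori}.

Integrate $\partial_te+\dv J_\eps=\Pi_\eps$ over $[0,t]$. It follows that almost every $t\in(0,T)$ is \emph{good} in the following sense: $e(u_\eps(t))\to\mu_t$ as measures, $u_\eps(t)\to2\chi_{E_t}-1$ in $L^1$, and
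\begin{equation}\label{eq:local}
c_0\int\zeta\,d|D\chi_{E_t}|\le\int\zeta\,d\mu_t\le\int\zeta\,d\beta+C\int_{E_t}|\nabla\zeta|\,dx\qquad(0\le\zeta\in C^1(\T)).
\end{equation}

The sets $E_t$ do not see collapsed interfaces. To retain these we put
\[
\tau_\eps(x)=\inf\{t<T:u_\eps(x,t)\ge-\tfrac12\}\wedge T,\qquad
\tau(x)=\liminf_{\eps\to0,\ x'\to x}\tau_\eps(x'),\qquad K_t=\{\tau\le t\}.
\]
The function $\tau$ is lower semicontinuous, so the sets $K_t$ are closed. A nondecreasing family of closed sets $F_t$ has the \emph{avoidance property} if, for every smooth mean curvature flow $(\Omega_s)_{0\le s\le s_0}$ of compact domains in $\R^d$,
\[
\Omega_0\cap F_t=\emptyset\quad\Longrightarrow\quad\Omega_s\cap F_{t-s}=\emptyset .
\]

\begin{lem}\label{lem:K}
\begin{enumerate}
\item There is $\eta_0>0$ such that for good $t$, $r\le\frac14$ and $y\in K_{t-r^2}$,
\begin{equation}\label{eq:dens}
r^{1-d}\mu_t(B_r(y))+r^{-d}|E_t\cap B_r(y)|\ge\eta_0 .
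\end{equation}
\item $\tau=\tau_*$ almost everywhere, and $\operatorname{spt}\mu_t\subset K_t$ for almost every $t$.
\item The family $K_t$ has the avoidance property.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma~\ref{lem:clear} with radius $r/2R$ at points $y_\eps\to y$ with $\tau_\eps(y_\eps)\to\tau(y)$ along a subsequence.

On compact subsets of $\{t<\tau(x)\}$ we have $u_\eps<-\frac12$ for small $\eps$. Hence $\tau\le\tau_*$ almost everywhere, and $\mu$ vanishes on this open set by \eqref{eq:well} with $\eta=\frac12$. For good $t$ and almost every $y\notin E_t$, the left side of \eqref{eq:dens} tends to $0$ with $r$. So $\tau(y)\ge t$ at these points, which proves (2).

For (3) we use the following classical result \cite{Chen,BSS}. Let $U_0:\R^d\to[-1,1]$ be smooth, constant near infinity, negative in the interior of $\Omega_0$ and positive outside $\Omega_0$, with $\nabla U_0\neq0$ on $\partial\Omega_0$. Then for $0<s\le s_0$ the solutions of \eqref{eq:ac} with initial value $U_0$ converge to $-1$ locally uniformly in the interior of $\Omega_s$. If $\Omega_0\cap K_t=\emptyset$, there are $t'>t$ and such a function $U_0$ with $u_\eps(\cdot,t')\le U_0$ for all small $\eps$. Comparison with the subsolution $u_\eps(\cdot,t'-s)$ gives $\tau\ge t'-s$ in the interior of $\Omega_s$. Applying this to small translates of $\Omega_0$ proves (3).
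\end{proof}

\subsection{Velocity and curvature}
Let $g$, $\mathbf j$, $\mathbf h$, $\omega'$, $\alpha'$ be the densities of the absolutely continuous parts of $\mu,J,H,\omega,\alpha$ with respect to $\lambda$, viewed as functions on $\T$. We have
\[
(\partial_tG(u_\eps))^2\le2\omega_\eps e,\qquad|J_\eps|^2\le\omega_\eps(e+\xi_+),\qquad|J_\eps+H_\eps|^2\le4\alpha_\eps(e+\xi_+).
\]
By convexity and \eqref{eq:disc} these inequalities pass to the limit:
\begin{equation}\label{eq:cs}
c_0^2\le2\omega'g,\qquad|\mathbf j|^2\le\omega'g,\qquad|\mathbf j+\mathbf h|^2\le4\alpha'g .
\end{equation}
In particular $g>0$. Moreover $g\ge c_0|\nabla\tau|$ by \eqref{eq:local} and the coarea formula.

Blow up the first equation of \eqref{eq:balance} isotropically at $(y,\tau(y))$. For almost every $y$, the measure $\lambda$ converges to a uniform measure on the plane $\{t=\nabla\tau(y)\cdot x\}$. By the differentiation theorem $(J,\mu)$ converges to $(\mathbf j,g)(y)$ times this measure. The source term disappears because $|\Pi|(B_r)=O(r^d)$. So $(\mathbf j,g)(y)$ is tangent to the plane, that is,
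\begin{equation}\label{eq:g}
g=\mathbf j\cdot\nabla\tau .
\end{equation}
Hence $\tau$ is approximately continuous and approximately differentiable with $\nabla\tau\ne0$ on a Borel set $\T'$ of full measure. On $\T'$ we define
\[
v=1/|\nabla\tau|,\qquad\nu=v\nabla\tau,\qquad\kappa=\mathbf h\cdot\nu/g,\qquad\Sigma_t=\T'\cap\{\tau=t\}.
\]
Up to an $\Ha$-null set, $\Sigma_t=\T'\cap\partial^*K_t$ for good $t$. With $\sigma_t=\Ha|_{\Sigma_t}$ the coarea formula reads $\lambda=v\,\sigma_t\,dt$.

By \eqref{eq:cs} and \eqref{eq:g} we have $\omega'\ge gv^2\ge c_0v$ and $4\alpha'\ge g(v+\kappa)^2\ge c_0(v+\kappa)^2/v$. The spatial marginal of $\alpha$ also dominates $\beta$. Therefore
\begin{equation}\label{eq:lower}
v\in L^1(\T),\qquad c_0\int_\T\frac{(v+\kappa)^2}{4v}\,dx+\cN\le\A_* .
\end{equation}

\begin{lem}\label{lem:touch}
For almost every $y\in\T'$ the following holds. If $\varphi$ is a quadratic polynomial with $\varphi(y)=0$, $\nabla\varphi(y)=\nu(y)$ and $\varphi\le0$ on $K_{\tau(y)}$ near $y$, then $(I-\nu\otimes\nu):D^2\varphi\le\kappa$ at $y$.
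\end{lem}

\begin{proof}
The exceptional set is measurable, so it suffices to consider almost every $t$ and $\sigma_t$-almost every $y$. We have $\dv M_t=-\mathbf hv\sigma_t$, and $\mu_t$ has density $gv$ with respect to $\sigma_t$. We may assume that $\sigma_t$ has the tangent plane $\nu(y)^\perp$, that $y$ is a Lebesgue point of $\mathbf hv$, and that $|M_t-M_0\sigma_t|(B_r(y))=o(r^{d-1})$ for a matrix $M_0$. Blowing up gives $M_0\nu=0$, and then $M_0=gv(I-\nu\otimes\nu)$ by \eqref{eq:M}.

The points at which a closed set is touched from outside by a ball are covered, up to an $\Ha$-null set, by countably many $C^2$ hypersurfaces \cite{MS}. If $\varphi$ exists, we may therefore also assume that $\sigma_t(B_r(y)\setminus\Gamma)=o(r^{d-1})$ for a $C^2$ hypersurface $\Gamma\ni y$ with normal $\nu(y)$.

Subtract $\gamma|x-y|^2$ from $\varphi$, where $\gamma>0$. Let $\chi$ be smooth and nondecreasing, zero on $(-\infty,0]$ and positive elsewhere, and put $\chi_r=\chi(1+\varphi/\gamma r^2)$. Near $y$, the restriction of $\chi_r$ to $K_t$ is bounded by $\chi(1)$ and vanishes outside $B_r(y)$. Since $\operatorname{spt}\mu_t\subset K_t$, we may test with $\chi_r\nabla\varphi$. As $M_t\ge0$, this gives
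\[
\int\chi_r\,D^2\varphi:dM_t\le\int\chi_r\,\nabla\varphi\cdot\mathbf h\,v\,d\sigma_t .
\]
On $\Gamma$ we have $|\varphi|\le C|x-y|^2$, so $\int\chi_r\,d\sigma_t\ge cr^{d-1}$. Dividing by this integral and letting $r\to0$ gives $M_0:D^2\varphi\le gv\kappa$. Now let $\gamma\to0$.
\end{proof}

\subsection{Parallel sets}
Let $F_t$ be a nondecreasing family of closed sets and $D(x,t)=\dist(x,F_t)$. A point with $0<D<\infty$ is \emph{regular} if $D$ is twice differentiable in $x$, in the sense of Alexandrov, and differentiable in $t$. Almost every such point is regular, and a regular point has a unique nearest point $y=x-D\nabla D$. The next lemma is a pointwise form of a standard property of subsolutions, cf.\ \cite{AS}.

\begin{lem}\label{lem:heat}
If $F_t$ has the avoidance property, then $\Delta D\le-\partial_tD$ at regular points.
\end{lem}

\begin{proof}
Let $(x,t)$ be regular and $\gamma>0$. Choose a smooth compact domain $\Omega_0\subset\{D(\cdot,t)\ge D(x,t)\}$ with $x\in\partial\Omega_0$, whose boundary has mean curvature vector $-(\Delta D-\gamma)\nabla D$ at $x$. Its flow $\Omega_s$ contains a point $x_s=x-s(\Delta D-\gamma)\nabla D+o(s)$. Avoidance for translates of $\Omega_0$ gives $\dist(x_s,F_{t-s})\ge D(x,t)$. If $y_s\in F_{t-s}$ is nearest to $x$, then $y_s\to y$ as $s\to0$. Hence
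\[
D(x,t)\le|x_s-y_s|=D(x,t-s)-s(\Delta D-\gamma)+o(s).\qedhere
\]
\end{proof}

From now on $D(x,t)=\dist(x,K_t)$. The following estimates rest on a Jacobian bound of Heintze--Karcher type \cite{HK}.

\begin{lem}\label{lem:par}
Let $0<a<b\le2a$ and $0<V\le1/b$. Let $\cB$ be the set of regular points with $a<D<b$ and $-\partial_tD\le V$.
\begin{enumerate}
\item If $(x,t)\in\cB$ and $y\in\Sigma_t$, then $-\partial_tD=v(y)$ and $\nabla D=\nu(y)$.
\item $\displaystyle\iint_\cB L(-\partial_tD,\Delta D)\le\exp(bV)(b-a)\int_\T\ell(v,\kappa)\,dx$.
\item The image of Lebesgue measure on $\cB$ under $(x,t)\mapsto(y,t)$ is at most $C(b-a)\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $D(x,\tau(z))\le|x-z|$ with equality at $z=y$. Approximate differentiation in $z$ gives $\partial_tD\,\nabla\tau(y)=-\nabla D$.

For (2) and (3) let $0<s<1$ and $x'=y+s(x-y)$, so that $D(x',t)=sD(x,t)$. The nearest point projection is monotone. Hence, for fixed $t$, the map $x\mapsto x'$ has a monotone Lipschitz inverse, given by $x=x'+(s^{-1}-1)(D\nabla D)(x',t)$. In particular $(x',t)$ is regular for almost all $(x,t)\in\cB$. At these points $\partial_tD(x',t)=\partial_tD(x,t)$, because $D(x,\cdot)\le D(x',\cdot)+|x-x'|$ with equality at $t$. So $\Delta D(x',t)\le V$ by Lemma~\ref{lem:heat}.

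The differential of the inverse has the eigenvalues $1/s$ and $1+(1-s)D(x,t)k_i$, where the $k_i$ are the tangential eigenvalues of $\nabla^2D(x',t)$. By monotonicity they are nonnegative almost everywhere. The Jacobian is thus at most $\exp(bV)/s$, and for Borel functions $f\ge0$
\begin{equation}\label{eq:jac}
\iint_\cB f(x',t)\,dx\,dt\le\frac{\exp(bV)}s\iint_{\{sa<D<sb\}}f\,dx\,dt .
\end{equation}

(2) Take $f=-\zeta(x)\partial_tD$ with $\zeta\ge0$ continuous. Integrate first in $t$ on the right, and then let $s\to0$. This gives
\[
\iint_\cB\zeta(y)(-\partial_tD)\,dx\,dt\le\exp(bV)(b-a)\int_\T\zeta\,dx,
\]
which extends to Borel functions $\zeta\ge0$. So at almost every point of $\cB$ with $\partial_tD<0$, the point $y$ lies in $\T'$ and satisfies Lemma~\ref{lem:touch}. Also $\tau(y)=t$, since otherwise $D(x,\cdot)$ would be constant to the left of $t$. For $z\in K_t$ we have $D(x+z-y,t)\le D(x,t)$. Taylor expansion, (1) and Lemma~\ref{lem:touch} now yield $\Delta D(x,t)\le\kappa(y)$. The choice $\zeta=\ell(v,\kappa)$ proves (2).

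(3) Put $r=sa$. Let $\cB_s\subset\cB$ be the set where $D(x,t+h)\ge D(x,t)-2Vh$ for $0\le h\le2r^2$. These sets increase to $\cB$ as $s\to0$. For small $s$, $(x,t)\in\cB_s$ and good $t'\in[t+r^2,t+2r^2]$, the set $K_{t'}$ misses $B_{r/2}(x')$. The relative isoperimetric inequality gives $|K_{t'}\cap B_{3r}(x')|\le Cr\mu_{t'}(B_{3r}(x'))$. With \eqref{eq:dens} we obtain
\[
1\le Cr^{-d-1}\mu\big(B_{3r}(x')\times[t,t+2r^2]\big).
\]
Multiply by $\zeta(x',t)$, where $\zeta\ge0$ is continuous, integrate over $\cB_s$, and use \eqref{eq:jac} and Fubini's theorem. Since $|\nabla D|=1$ and $\Delta D\le(d-1)/D$, the set $\{sa<D(\cdot,t)<sb\}$ has volume at most $Cs(b-a)r^{d-1}$ in each ball of radius $3r$. Hence
\[
\iint_{\cB_s}\zeta(x',t)\,dx\,dt\le C(b-a)\int\zeta\,d\mu+o(1),
\]
and $s\to0$ proves (3).
\end{proof}

\section{Covering the nucleation set}\label{s:nuc}

\begin{lem}\label{lem:thin}
For every $\gamma\in(0,1)$ there is $\eta\in(0,1)$ with the following property. Let $Q$ be a closed cube of side $r\le\frac14$, and $Q'$ the concentric open cube of side $(1+\gamma)r$. If $|K_{t+r^2}\cap Q'|\le\eta r^d$, then $K_t\cap Q$ is covered by finitely many open convex sets $C_i\subset Q'$ with
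\[
c_0\sum_iP(C_i)\le\beta(Q')+\gamma r^{d-1}.
\]
\end{lem}

\begin{proof}
Take counterexamples with $\eta_j\to0$. Then $K_t\cap Q\neq\emptyset$ and $K_{t+r^2}\ne\T$, so $[t,t+r^2]\subset[0,T)$. Rescale parabolically to $r=1$, $t=0$ and a fixed cube, and mark the rescaled objects by $j$. We have $\beta^j(Q')\le c_0P(Q')$, since otherwise $Q'$ itself would be an admissible covering.

By $|w|\le\partial_tu$ and Fatou's lemma there are good times $s_j\in(\frac12,1)$ with
\[
\liminf_{\eps\to0}\int_{Q'}|w(u^j_\eps(s_j))|\le5\eta_j .
\]
By \eqref{eq:local}, a subsequence of $\mu^j_{s_j}$ converges in $Q'$ to a measure $\bar\mu$ with $\bar\mu(Q')\le\liminf\beta^j(Q')$. We may assume that $K_0^j\cap Q$ converges in the Hausdorff distance to a compact set $N$. By \eqref{eq:dens}, $\bar\mu(\overline B_\varrho(y))\ge\eta_0\varrho^{d-1}$ for $y\in N$ and small $\varrho$.

A diagonal sequence $u^j_{\eps_j}(\cdot,s_j)$ satisfies the hypotheses of Lemma~\ref{lem:double}. So $N$ is rectifiable and $2c_0\Ha(N)\le\bar\mu(Q')$. Up to a set of small measure, $N$ is a finite disjoint union of compact subsets of $C^1$ hypersurfaces. Using Vitali's theorem, cover almost all of these by thin flat cylinders, and cover the rest of $N$ by balls. By compactness we obtain finitely many open convex sets $C_i\subset Q'$ that cover $N$ and satisfy $c_0\sum P(C_i)\le2c_0\Ha(N)+\gamma/2$. For large $j$ they cover $K_0^j\cap Q$, a contradiction.
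\end{proof}

For small $R$ and $0<U\le1/R$ consider the almost local minima of $\tau$,
\[
Z(R,U)=\{y:\ \tau\ge\tau(y)-8R/U\text{ in }B_R(y)\}.
\]

\begin{prop}\label{prop:Z}
\begin{enumerate}
\item There are $c,C>0$, independent of $R$ and $U$, such that
\[
|Z(R,U)+B_{2R}|\le CR+C|\{v\ge cU\}|.
\]
\item Fix $\theta\in(0,1)$. As $R\to0$, the set $Z(R,\theta/R)$ can be covered by finitely many open convex sets $C_i$ of diameter at most $R$ with $c_0\sum_iP(C_i)\le\cN+o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in Z(R,U)$ let $F_y=B_R(y)\cap K_{\tau(y)+R^2}$. On $F_y$ the function $\tau$ takes values in an interval of length $9R/U$. The coarea formula and \eqref{eq:local} give
\[
\int_{F_y}|\nabla\tau|\le C\frac RU\big(\beta(B_{2R}(y))+R^{d-1}\big).
\]
Consequently, for $\eta,\Lambda>0$,
\begin{equation}\label{eq:fast}
|F_y|\ge\eta R^d\ \text{ and }\ \beta(B_{2R}(y))\le\Lambda R^{d-1}
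\quad\Longrightarrow\quad v\ge c(\eta,\Lambda)U\text{ on half of }F_y .
\end{equation}

(1) If $\tau(y)+R^2\ge T$, then $F_y=B_R(y)$. Otherwise apply \eqref{eq:dens} with radius $R/2$, and \eqref{eq:local}, at a good time in $(\tau(y)+R^2/4,\tau(y)+R^2)$. In both cases $R^{1-d}\beta(B_{2R}(y))+R^{-d}|F_y|\ge c$. By \eqref{eq:fast}, a maximal $4R$-separated subset of $Z(R,U)$ has at most $CR^{1-d}+CR^{-d}|\{v\ge cU\}|$ points. This proves (1).

(2) Let $Z=Z(R,\theta/R)$ and $Z'=Z+B_{2R}$. By (1) and $v\in L^1$ we have $|Z'|\le CR$ for small $R$. Hence $\beta(Z')\le\cN+o(1)$. Fix $\gamma\in(0,1)$ and $\Lambda>0$, and take $\eta$ from Lemma~\ref{lem:thin}. Divide $\T$ into cubes $Q$ of side $r$, where $R/4\le\sqrt d\,r\le R/2$. By averaging over translations of the grid we may assume that $\sum_Q\beta(Q'\cap Z')\le(1+\gamma)^d\beta(Z')$.

At most $CR^{1-d}$ cubes meet $Z$. For each of them let $t=\sup_{Z\cap Q}\tau$, so that $Z\cap Q\subset K_t$. If $|K_{t+r^2}\cap Q'|\le\eta r^d$, we use the covering from Lemma~\ref{lem:thin}. These cubes contribute at most $(1+\gamma)^d\beta(Z')+C\gamma$.

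Each remaining cube is covered by $Q'$. It contains a point $y\in Z$ with $\tau(y)\ge t-r^2$, and then $|F_y|\ge\eta r^d$. By \eqref{eq:fast}, either
\[
\beta(B_{2R}(y))>\Lambda R^{d-1}\qquad\text{or}\qquad\int_{B_R(y)\cap\{v\ge c'/R\}}v\,dx\ge c'R^{d-1},
\]
where $c'>0$ does not depend on $R$. These balls have bounded overlap and $v\in L^1$. So the remaining cubes have total perimeter at most $C/\Lambda+o(1)$. Let $R\to0$, then $\Lambda\to\infty$ and $\gamma\to0$.
\end{proof}

\section{Approximation by smooth evolutions}\label{s:dens}

The aim of this section is the following density theorem.

\begin{thm}\label{thm:dens}
The limit constructed in Section~\ref{s:lim} satisfies
\[
\A(T)\le c_0\int_\T\ell(v,\kappa)\,dx+\cN .
\]
\end{thm}

\subsection{A smoothing lemma}
For a function $\Psi(x,t)$ that is nonincreasing in $t$ let $n=\nabla\Psi/|\nabla\Psi|$ and
\[
\cL(\Psi)=|\nabla\Psi|^{-1}L\big(-\partial_t\Psi,\ (I-n\otimes n):\nabla^2\Psi\big),
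\]
with derivatives taken pointwise almost everywhere. For a distance function, $\cL(\Psi)=L(-\partial_t\Psi,\Delta\Psi)$.

\begin{lem}\label{lem:smooth}
Let $\rho>0$. Let $\Psi:\T\times\R\to[0,\infty)$ be Lipschitz and nonincreasing in $t$, with $\Psi(\cdot,t_0)>2\rho$ and $\Psi(\cdot,t_1)=0$. Assume that $\nabla^2\Psi$ is bounded above in $\{\Psi>\rho/2\}$ in the sense of distributions, and that $|\nabla\Psi|^{-3/2}$ is integrable on $\{\rho<\Psi<2\rho\}$. Then
\[
\A(t_1-t_0)\le\frac{c_0}\rho\iint_{\{\rho<\Psi<2\rho\}}\cL(\Psi).
\]
\end{lem}

\begin{proof}
Let $\Psi_k$ be space-time mollifications of $\Psi$. Their first derivatives and spatial Hessians converge almost everywhere to those of $\Psi$ in $\{\Psi>\rho\}$. Let $\iota(x)=(\cos2\pi x_i,\sin2\pi x_i)_{i\le d}$, let $p$ be uniformly distributed in the unit ball of $\R^{2d}$, and put
\[
\tilde\Psi=\Psi_k-\eta t+\eta\,p\cdot\iota(x).
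\]
By \eqref{eq:ell}, $0\le\cL(\tilde\Psi)\le C/|\nabla\tilde\Psi|$ in $\{\Psi>\rho\}$. The random vector $\nabla(p\cdot\iota)(x)$ has a bounded density with bounded support. Since $d\ge2$,
\[
\mathbb E|\nabla\tilde\Psi|^{-3/2}\le C\max(\eta,|\nabla\Psi_k|)^{-3/2}.
\]
This gives uniform integrability, first as $k\to\infty$ and then as $\eta\to0$. In this iterated limit $\mathbb E\iint\cL(\tilde\Psi)\to\iint\cL(\Psi)$, with both integrals taken over $\{\rho<\Psi<2\rho\}$.

Fix $\gamma>0$ and let $\rho+\gamma<\rho'<2\rho-\gamma$. For small $\eta$ and large $k$, the level set $\{\tilde\Psi=\rho'\}$ lies in $\{\rho<\Psi<2\rho\}$ and is the graph of a smooth function $\tilde\tau:\T\to(t_0,t_1)$. The map $(x,t,p,\rho')\mapsto(\nabla\tilde\Psi,\tilde\Psi-\rho')$ is a submersion, so $\tilde\tau$ is a Morse function for almost all $(p,\rho')$. The change of variables $\rho'=\tilde\Psi(x,t)$ gives $\int\cS(\tilde\tau)\,d\rho'\le c_0\iint\cL(\tilde\Psi)$. Take expectations, pass to the limit, and let $\gamma\to0$.
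\end{proof}

\subsection{Proof of Theorem \ref{thm:dens}}
Fix $V\ge1$ and $\theta\in(0,1)$. Below, $o(1)$ refers to $\delta\to0$, and $c,C$ do not depend on $V,\theta,\delta$.

\emph{Step 1: inf-convolution.}
Set
\[
r_0=V\delta^2/\theta,\qquad V_r=V\delta^2/\max(r,r_0)^2,\qquad\Phi(r)=\int_0^r\frac{dr'}{V_{r'}} .
\]
Then $V_\delta=V$ and $V_0=V_{r_0}=\theta/r_0$. For $R\ge r_0$ we have $RV_R=\theta r_0/R$ and $\Phi(2R)\le8R/V_R$. Define
\[
\psi(x)=\min_{|x-y|\le\delta}\big(\tau(y)+\Phi(|x-y|)\big),\qquad
F_t=\{\psi\le t\}=\bigcup_{0\le r\le\delta}\big(K_{t-\Phi(r)}+\overline B_r\big).
\]
The sets $F_t$ are closed. As unions of space-time translates of $K_t$ they have the avoidance property. Let $\tilde D(x,t)=\dist(x,F_t)$. By Lemma~\ref{lem:heat} and \eqref{eq:ell},
\begin{equation}\label{eq:crude}
\cL(\tilde D)\le(\partial_t\tilde D)^2
\end{equation}
at regular points of $\tilde D$. At such a point
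\begin{equation}\label{eq:radius}
\tilde D(x,t)=\min_{0\le r\le\delta}\big(D(x,t-\Phi(r))-r\big).
\end{equation}
If $r$ is a minimizer, then $\tilde D(x,t+\Phi(r')-\Phi(r))\le\tilde D(x,t)+r-r'$ for $r'\in[0,\delta]$ near $r$. Hence
\begin{equation}\label{eq:speed}
-\partial_t\tilde D\ge V_r\ \text{ if }r<\delta,\qquad-\partial_t\tilde D\le V_r\ \text{ if }r>0 .
\end{equation}

\emph{Step 2: adding the nuclei.}
By Proposition~\ref{prop:Z}(2) and a slight enlargement, $Z(r_0,V_0)$ is contained in a finite union $S$ of smooth compact convex bodies $C_i$ of diameter at most $2r_0$, with $c_0\sum P(C_i)\le\cN+o(1)$. We claim that
\begin{equation}\label{eq:lip}
F_t\subset(F_{t-s}\cup S)+\overline B_{V_0s}\qquad(s>0).
\end{equation}
Let $x\in F_t$ and $U>V_0$, and let $x'$ minimize $\psi(x')+|x-x'|/U$ over $\overline B_{Us}(x)$. If $x'$ lies on the boundary, then $x'\in F_{t-s}$. Otherwise the minimum defining $\psi(x')$ is attained at $y=x'$, since moving towards a minimizer $y\ne x'$ decreases $\psi$ at rate at least $1/V_0$. Then $x'\in Z(r_0,V_0)\subset S$. Letting $U\to V_0$ proves \eqref{eq:lip}. In particular $F_0\subset S$.

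Choose interior points $x_i\in C_i$, let $S_t=\bigcup_i\big(x_i+(1+t/\delta)(C_i-x_i)\big)$, and define
\[
\Psi(x,t)=\begin{cases}
\min_i\sqrt{\dist(x,x_i)^2+(t+\delta)^2}&t\le-\delta,\\
\dist(x,S_t)&-\delta\le t\le0,\\
\dist(x,S\cup F_t)&t\ge0 .
\end{cases}
\]
By \eqref{eq:lip}, $\Psi$ is Lipschitz with $0\le-\partial_t\Psi\le V_0$. For every $\rho\le r_0/2$ it satisfies the hypotheses of Lemma~\ref{lem:smooth} with $t_0=-2\delta$ and $t_1=T$.

For $t<0$ the sublevel sets of $\Psi$ are unions of growing convex sets. For each of these, $L\le v\kappa+v^2/4$, and the integral of $v\kappa$ is the increase of perimeter. So the times $t<-\delta$ contribute $O(\rho^{d-1})$ for each $i$ to $\rho^{-1}\iint\cL(\Psi)$. For $-\delta<t<0$ the velocity is at most $2r_0/\delta\le1$, and the contribution is at most $\sum_i\big(P(C_i+B_{2\rho})+|C_i+B_{2\rho}|\big)$. Since $|C_i|\le2r_0P(C_i)$, we can fix $\rho=\rho(\delta)\le r_0/2$ so small that
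\begin{equation}\label{eq:seed}
\frac{c_0}\rho\iint_{\{\rho<\Psi<2\rho,\ t<0\}}\cL(\Psi)\le\cN+o(1).
\end{equation}

For $t>0$ we have $\cL(\Psi)=0$ almost everywhere on $\{\Psi=\dist(\cdot,S)\}$. On the complement $\Psi=\tilde D$, and the derivatives agree almost everywhere. It remains to estimate the integral of $\cL(\Psi)$ over $\mathcal R\cap\{\Psi=\tilde D\}$, where $\mathcal R=\{\rho<\tilde D<2\rho\}$. Let $\mathcal C\subset\mathcal R$ be the set where $r=\delta$ is a minimizer in \eqref{eq:radius}, and let $\mathcal O=\mathcal R\setminus\mathcal C$.

\emph{Step 3: the main term.}
On $\mathcal C$ we have $\tilde D(x,t)=D(x,t-\Phi(\delta))-\delta$, and the derivatives agree almost everywhere. By \eqref{eq:speed}, the time shift of $\mathcal C$ is contained, up to a null set, in the set $\cB$ of Lemma~\ref{lem:par} with $a=\delta+\rho$ and $b=\delta+2\rho$. Therefore
\begin{equation}\label{eq:contact}
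\frac1\rho\iint_{\mathcal C}\cL(\tilde D)\le\exp(2\delta V)\int_\T\ell(v,\kappa)\,dx .
\end{equation}

\emph{Step 4: the set $\mathcal O$ is small.}
We show that
\begin{equation}\label{eq:O}
\limsup_{\delta\to0}\rho^{-1}|\mathcal O|\le V^{-1}|\{v\ge V\}| .
\end{equation}
All limits below are taken along a subsequence that realizes the upper limit.

For fixed $x$ we have $\int(-\partial_t\tilde D)\chi_{\mathcal R}\,dt\le\rho$, and the times with $(x,t)\in\mathcal R$ lie between $\inf_{B_{2\delta}(x)}\tau$ and $\tau(x)$. As $\tau$ is lower semicontinuous,
\begin{equation}\label{eq:vol}
\lim\rho^{-1}(-\partial_t\tilde D)\chi_{\mathcal R}\le\lambda
\end{equation}
as measures. On the other hand, $\rho^{-1}\chi_{\mathcal R}$ is the modulus of the spatial gradient of $\min(1,(2-\tilde D/\rho)_+)$, and this function converges pointwise to $\chi_{K_t}$. By lower semicontinuity of the total variation,
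\begin{equation}\label{eq:area}
\lim\rho^{-1}\chi_{\mathcal R}\ge|D\chi_{K_t}|\,dt\ge v^{-1}\lambda .
\end{equation}

On $\mathcal O$ we have $-\partial_t\tilde D\ge V$ by \eqref{eq:speed}. So \eqref{eq:vol} gives $\rho^{-1}\chi_{\mathcal O}\to p\lambda$ with $0\le p\le1/V$. By Lemma~\ref{lem:par}(3), the image of $\rho^{-1}\chi_{\mathcal C}$ under the time shift and the nearest point projection is $m_\delta\mu$ with $0\le m_\delta\le C$. Let $m$ be a weak-$*$ limit of $m_\delta$ in $L^\infty(\mu)$. Points are moved by $O(\delta)$, so $\rho^{-1}\chi_{\mathcal C}\to m\mu$. By Lemma~\ref{lem:par}(1), the limit of $\rho^{-1}(-\partial_t\tilde D)\chi_{\mathcal C}$ is at least $\min(v,V)\,mg\,\lambda$. Taking densities with respect to $\lambda$ in \eqref{eq:vol} and \eqref{eq:area}, we find
\[
Vp+\min(v,V)\,mg\le1\le vp+v\,mg .
\]
Hence $p=0$ almost everywhere on $\{v<V\}$, which proves \eqref{eq:O}.

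On the part of $\mathcal O$ where \eqref{eq:radius} has a minimizer $r\ge\delta/4$, the estimates \eqref{eq:crude} and \eqref{eq:speed} give $\cL(\tilde D)\le(16V)^2$. By \eqref{eq:O} this part contributes at most $CV|\{v\ge V\}|+o(1)$ to $\rho^{-1}\iint\cL(\Psi)$.

\emph{Step 5: large velocities.}
Consider a point of $\mathcal R\cap\{\Psi=\tilde D\}$ with a minimizer $r<\delta/4$. Let $R$ be the smallest of the numbers $2^kr_0$, $k\ge0$, with $R\ge r$. Then $R\le\delta/2$. Almost everywhere $-\partial_t\Psi\le4V_R$, by \eqref{eq:speed} if $R>r_0$ and by Step 2 if $R=r_0$.

Let $y\in K_{t-\Phi(r)}$ be nearest to $x$, so that $|x-y|=\tilde D+r<2R$. For $z\in B_R(y)$ we have $|x-z|-(r+R)<\tilde D$, hence $z\notin K_{t-\Phi(r+R)}$. It follows that
\[
\tau(z)>t-\Phi(2R)\ge\tau(y)-8R/V_R .
\]
Thus $x\in Z(R,V_R)+B_{2R}$. By \eqref{eq:crude} we have $\cL(\Psi)\le4V_R(-\partial_t\Psi)$. We integrate in $t$ and use Proposition~\ref{prop:Z}(1). The contribution of all these points to $\rho^{-1}\iint\cL(\Psi)$ is at most
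\[
C\sum_RV_R\big(R+|\{v\ge cV_R\}|\big)\le C\theta+C\int_{\{v\ge cV\}}v\,dx .
\]
Here we used $RV_R=2^{-k}\theta$ and that the numbers $V_R\ge V$ form a geometric sequence.

\emph{Step 6: conclusion.}
Lemma~\ref{lem:smooth}, \eqref{eq:seed}, \eqref{eq:contact} and Steps 4 and 5 give
\[
\A(T+2\delta)\le c_0\int_\T\ell(v,\kappa)\,dx+\cN+C\theta+C\int_{\{v\ge cV\}}v\,dx+o(1).
\]
Use \eqref{eq:scale} and let $\delta\to0$. Then let $\theta\to0$ and $V\to\infty$. Since $v\in L^1$, the theorem follows. \qed

\subsection{Proofs of the main results}
Theorem~\ref{thm:dens}, \eqref{eq:lower} and Proposition~\ref{prop:up} give
\[
\A(T)\le c_0\int_\T\ell(v,\kappa)\,dx+\cN\le c_0\int_\T\frac{(v+\kappa)^2}{4v}\,dx+\cN\le\A_*\le\A(T).
\]
Since $\A_*$ was an arbitrary limit point of $\A_\eps(T)$, Theorem~\ref{thm:main} follows. Equality in the second inequality means that $|\kappa|\le v$ almost everywhere. Together with Lemma~\ref{lem:mono} and $\lambda=v\sigma_t\,dt$, this proves Theorem~\ref{thm:paths}.

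For fixed $\eps$, the bound \eqref{eq:apriori} and weak lower semicontinuity show that
\[
\inf\{\cS_\eps(u):u(0)=-1,\ \|u(T)-1\|_Y\le\gamma\}\to\A_\eps(T)\qquad(\gamma\to0).
\]
By the large deviation principle the two inner limits in Corollary~\ref{cor} therefore equal $-\A_\eps(T)$. The corollary now follows from Theorem~\ref{thm:main}. \qed

\end{document}
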